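\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\Exp}{\mathbf{E}}
\newcommand{\Bin}{\mathrm{Bin}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\cN}{\mathcal N}
\newcommand{\Av}{\mathsf A}
\newcommand{\Yes}{{\sf Yes}}
\newcommand{\No}{{\sf No}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ket}[1]{|#1\rangle}

\title{An $\widetilde\Omega(n^{1/8})$ Quantum and an $\Omega(\sqrt n)$ Classical Lower Bound\\ for Monotonicity Testing over the Hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A monotonicity tester must tell monotone functions $f:\{0,1\}^n\to\{0,1\}$ from those that are $\eps$-far from monotone. We prove that, for an absolute constant $\eps>0$, every quantum tester makes $\Omega(n^{1/8}/\log^3 n)$ queries. No superconstant quantum query lower bound was known for this problem. The proof uses a reduction from Lipschitz testing on $\Theta(\sqrt n)$ variables. Combined with set disjointness, the same reduction shows that adaptive, two-sided classical testers for functions with $r$ values need $\Omega(\min\{r\sqrt n/\eps,\,n\})$ queries. For constant $\eps$ and every $r$, this matches the known testers up to logarithmic factors. For unrestricted ranges, we show that the quantum query complexity is $\Theta(\sqrt{n/\eps})$.
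\end{abstract}

\section{Introduction}

Monotonicity over the hypercube is one of the oldest problems in property testing. Order $\{0,1\}^n$ coordinatewise. A function $f$ on it is \emph{monotone} if $x\preceq y$ implies $f(x)\le f(y)$. It is \emph{$\eps$-far from monotone} if it differs from every monotone function on at least $\eps2^n$ points. An \emph{$\eps$-tester} queries $f$ and distinguishes these two cases with probability at least $2/3$. A \emph{quantum} tester queries in superposition, through the unitary $\ket{x,b}\mapsto\ket{x,b+f(x)}$. All lower bounds in this paper allow adaptivity and two-sided error.

Goldreich et al.~\cite{GGLRS00} tested Boolean functions with $O(n/\eps)$ queries. Chakrabarty and Seshadhri~\cite{CS13a} gave the first $o(n)$ tester and suggested that $\sqrt n$ is the right answer. After an improvement in~\cite{CST14}, Khot, Minzer and Safra~\cite{KMS18} reached $\widetilde O(\sqrt n/\eps^2)$. This is nearly optimal for non-adaptive testers~\cite{FLNRRS02,CDST15,CWX17}. For adaptive testers, Belovs and Blais~\cite{BB16} proved a lower bound of $\widetilde\Omega(n^{1/4})$, and Chen, Waingarten and Xie~\cite{CWX17} raised it to $\widetilde\Omega(n^{1/3})$. Chen et al.~\cite{CCCPS25} recently obtained $\Omega(n^{1/2-c})$ for every $c>0$, at a distance $\eps_c$ that vanishes with $c$.

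Much less is known about quantum testers. Belovs and Blais~\cite{BB15} gave one that makes $O(n^{1/4}\eps^{-1/2}\log n)$ queries. Naik~\cite{Nai26} proved tight bounds for testers that only receive copies of the state $\sum_x\ket{x,f(x)}$, and her table of known results has no lower bound for quantum queries. An exponential quantum speedup had thus not been excluded. Our main result excludes it.

\begin{theorem}\label{thm:main}
There is a constant $\eps_0>0$ such that every quantum $\eps_0$-tester for monotonicity of $f:\{0,1\}^n\to\{0,1\}$ makes $\Omega(n^{1/8}/\log^3 n)$ queries.
\end{theorem}

The first step of the proof is a reduction, which also gives a short proof of a $\sqrt n$ classical bound with no loss in the exponent and no logarithmic loss.

\begin{theorem}\label{thm:classical}
There is a constant $\eps_0>0$ such that, for all $r\ge2$ and $0<\eps\le\eps_0$, every randomized $\eps$-tester for monotonicity of $f:\{0,1\}^n\to\{0,\dots,r-1\}$ makes $\Omega(\min\{r\sqrt n/\eps,\,n\})$ queries.
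\end{theorem}

Black, Kalemaj and Raskhodnikova~\cite{BKR20} test such functions with $\widetilde O(\min\{r\sqrt n,n\})$ queries for constant $\eps$. Their matching lower bound covers only non-adaptive, one-sided testers. For general testers, the bounds in terms of $r$ were $\Omega(\min\{r^2,n\})$~\cite{BBM12} and its $\eps$-dependent version~\cite{BH13}. Theorem~\ref{thm:classical} shows that, for constant $\eps$ and any range size, adaptivity and two-sided error together save at most logarithmic factors.

When the range is unrestricted we determine the quantum complexity up to a constant, on hypergrids as well. The hypercube is the case $k=2$.

\begin{theorem}\label{thm:real}
Let $k\ge 2$ be a power of two, $n=d\log_2k$, and $2^{-n/2}\le\eps\le1/4$. If $R$ is large enough in terms of $n$, the quantum query complexity of $\eps$-testing monotonicity of $f:[k]^d\to\{0,\dots,R\}$ is $\Theta(\sqrt{n/\eps})$.
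\end{theorem}

\begin{remark}[The remaining gap]
Theorem~\ref{thm:main} does not match the upper bound of~\cite{BB15}. The quantum exponent for Boolean functions lies between $1/8$ and $1/4$, and we do not determine it.
\end{remark}

\subsection{Main Ideas}

If $h:\{0,1\}^m\to\{-1,0,1\}$ changes by at most $1$ across every edge, then $|z|+h(z)$ is monotone. This observation underlies the lower bounds of Blais, Brody and Matulef~\cite{BBM12}. Thresholding it gives a Boolean function, but $h$ then matters on only two layers, which hold an $O(1/\sqrt m)$ fraction of the cube.

We put the two layers far above the middle. They are then exponentially small, but they carry a \emph{constant fraction of everything above them}. We paste many copies of this function onto random $m$-tuples of the $n$ variables, as in Talagrand's random DNF~\cite{Tal96}, until the copies cover a constant fraction of $\{0,1\}^n$. Overlaps are resolved as in~\cite{BB16,CWX17}. This works for $m=\Theta(\sqrt n)$ and reduces Lipschitz testing on $m$ variables to monotonicity testing on $n$ variables. Jha and Raskhodnikova~\cite{JR13} showed by set disjointness that the former takes $\Omega(m)$ classical queries, and Theorem~\ref{thm:classical} follows. (Two off-center layers also appear in the relative-error lower bounds of~\cite{CDH25}.)

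The disjointness instances are built from parities, which quantum algorithms learn easily. More generally, Fourier sampling exposes a direction that is violated on a constant fraction of the cube. So the violated direction must vary from place to place. We cover part of $\{0,1\}^m$ by many small \emph{cells}, each being the set where a Gaussian field is very large. In a \No{} instance every cell has its own secret direction, across which its field changes sign.

For the analysis we keep the fields in superposition, in the spirit of Zhandry~\cite{Zha19}. A query at $x$ leaves Hermite excitations in a field, and these remember $x$ approximately. We build a map $V$ from \Yes{} states to \No{} states that reads the required sign off one excitation. If the excitations of a cell are spread over distance $d$, then $V$ errs by about $\sqrt{d/m}$ per query. We also show that one query increases $\sqrt d$ by only a polylogarithmic amount. Thus $q$ queries cause total error about $q^2/\sqrt m$, which gives the bound $m^{1/4}=n^{1/8}$.

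\subsection{Boundary as dimension}

A monotone Boolean function has $O(\sqrt n)$ sensitive edges per point on average. The testers of~\cite{KMS18,BB15} use this as a limit on how much boundary can surround a violation. The reduction shows that a function can make full use of this allowance. The $\Theta(\sqrt n)$ sensitive directions at a typical point can serve as the coordinates of an entire undirected hypercube, carrying an arbitrary Lipschitz function. With $r$ values the allowance is $\min\{r\sqrt n,n\}$, which is the quantity in Theorem~\ref{thm:classical}.

\section{The Reduction and the Hard Instances}

Asymptotic notation hides absolute constants, and $n,m$ are sufficiently large. We write $|x|$ for the number of ones in $x$, and $B(x)$ for the set consisting of $x$ and its neighbors. A \emph{jump} of $h:\{0,1\}^m\to\{-1,0,1\}$ is an edge with values $1$ and $-1$ at its ends. Call $h$ \emph{Lipschitz} if it has no jumps, and \emph{$\gamma$-rough} if it has at least $\gamma2^m$ vertex-disjoint jumps.

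Let $C_0$ be a large constant, and suppose that
\begin{equation}\label{eq:params}
C_0\sqrt n\le m\le n/C_0,\qquad 2\le r\le m/\sqrt n .
\end{equation}
Set $\lambda=\sqrt n/m$ and $\tau=\lceil m/2+\sqrt n\,\rceil$. A \emph{term} is a tuple $T\in[n]^m$. For $x\in\{0,1\}^n$, let $x[T]=(x_{T(1)},\dots,x_{T(m)})$. The term is \emph{active} at $x$ if $|x[T]|\ge\tau$. The reduction uses a list of terms $T_1,\dots,T_N$, to be fixed later.

\begin{framed}
\noindent{\bf lift$(h)$.} Pick a uniformly random automorphism $\alpha$ of $\{0,1\}^m$ (permute the coordinates and add a mask). Define $f:\{0,1\}^n\to\{0,\dots,r-1\}$ as follows.
\begin{enumerate}
\item If no term is active at $x$, then $f(x)=0$.
\item If at least two terms in the list are active at $x$, then $f(x)=r-1$.
\item If $T$ is the only active term, then $f(x)$ is $|x[T]|-\tau+h(\alpha(x[T]))$, truncated to $[0,r-1]$.
\end{enumerate}
\end{framed}

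Each value of $f$ depends on at most one value of $h$, at a known point. So a query to $f$ costs one classical query, or two quantum queries, to $h$. We need a binomial estimate. Let $b_p(t)=\Pr[\Bin(m,p)=t]$ and $b=b_{1/2}(\tau)$.

\begin{proposition}\label{prop:bin}
Let $1/2\le p\le1/2+2/\sqrt n$. {\em (a)} If $\tau\le t\le\tau+1/\lambda$, then $b_p(t)=\Theta(b)$. {\em (b)} $\Pr[\Bin(m,p)\ge\tau]\le C_1b/\lambda$ for an absolute constant $C_1$.
\end{proposition}

\begin{proof}
Write $p=1/2+\nu$. In the range of (a) we have $2t-m=\Theta(\sqrt n)$, so
\[
b_p(t)/b_{1/2}(t)=(1-4\nu^2)^{m-t}(1+2\nu)^{2t-m}=\Theta(1).
\]
In that range $b_{1/2}(t+1)/b_{1/2}(t)=1-\Theta(\lambda)$, and (a) follows. By \eqref{eq:params}, $\nu\le\lambda/2$. Hence for all $t\ge\tau$, the ratio $b_p(t+1)/b_p(t)$ is at most $\frac{1-2\lambda}{1+2\lambda}\cdot\frac{1+\lambda}{1-\lambda}\le1-\lambda$. This gives (b).
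\end{proof}

\subsection{Going from Lipschitz to monotone}

\begin{lemma}\label{lem:lift}
There is a constant $c_0>0$ such that, under \eqref{eq:params}, some list of terms has the following properties. If $h$ is Lipschitz, then $f={\bf lift}(h)$ is monotone. If $h$ is $\gamma$-rough, then with probability at least $c_0\gamma$, the function $f$ is $(c_0\gamma r\sqrt n/m)$-far from monotone.
\end{lemma}

\begin{proof}
Let $h$ be Lipschitz and $x\preceq y$. Every term active at $x$ is active at $y$. So $f(x)=0$, or $f(y)=r-1$, or both points have the same unique active term $T$. In the last case $|y[T]|-|x[T]|$ is the Hamming distance between $x[T]$ and $y[T]$, which bounds the change in $h$. Hence $f(x)\le f(y)$.

Now choose $N=\lceil\lambda/(2C_1b)\rceil$ independent uniform terms. Since $b=O(1/\sqrt m)=O(\lambda)$, we have $N=\Theta(\lambda/b)$. Call an edge $(x,y)$, with $y=x+e_i$, \emph{clean} if exactly one term $T$ is active at $y$, the index $i$ occurs exactly once in $T$, and $\tau\le|x[T]|\le\tau+r-2$. Let $c(x)\le m$ be the number of clean edges going up from $x$.

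Fix $x$ with $n/2\le|x|\le n/2+\sqrt n$. At least a third of all points are of this form. For a given term $T$, the weight $|x[T]|$ is $\Bin(m,|x|/n)$, so it lies in $[\tau,\tau+r-2]$ with probability $\Theta(rb)$. In particular $\Pr[c(x)>0]=O(r\lambda)$.

Condition on a string $x[T]$ of such a weight. It has at least $m/3$ zeros. The index at a given zero position occurs only once in $T$ with probability at least $1-3m/n\ge1/2$. Given $T$, the other $N-1$ terms are all inactive at the corresponding neighbor of $x$ with probability at least $1/2$, by Proposition~\ref{prop:bin}(b). Thus $\Exp[c(x)]=\Omega(Nrbm)=\Omega(r\lambda m)$.

Together these two estimates give $\Pr[c(x)\ge\kappa m]=\Omega(r\lambda)$ for a small constant $\kappa>0$. Fix the terms so that $G=\{x:c(x)\ge\kappa m\}$ has size $\Omega(r\lambda2^n)$.

Let $h$ be $\gamma$-rough, and fix $\lceil\gamma 2^m\rceil$ disjoint jumps. Call a clean edge $(x,y)$ with term $T$ \emph{broken} if $(\alpha(x[T]),\alpha(y[T]))$ is one of these jumps, directed from $1$ to $-1$. This pair is a uniformly random directed edge, so a clean edge is broken with probability at least $\gamma/m$. A broken edge has $f(x)=|x[T]|-\tau+1=f(y)+1$, so it violates monotonicity. Broken edges are vertex-disjoint, since either endpoint determines $T$, then the jump, and then the index $i$.

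The number of broken edges going up from $G$ is therefore at most $|G|$, and its mean is at least $\kappa\gamma|G|$. So it is at least $\kappa\gamma|G|/2$ with probability at least $\kappa\gamma/2$. Any monotone function differs from $f$ at an endpoint of each such edge.
\end{proof}

\subsection{Cells with secret directions}\label{sec:cells}

Set $M=m^{10}$ and $\delta=(\ln m)^{-3}$. Let $\theta=\Theta(\sqrt{\log m})$ be the value that a standard Gaussian exceeds with probability $1/M$. In $\mathbb R^2$, define
\[
\phi_0=(\sqrt{1-\delta},\sqrt\delta),\qquad\phi_1=(\sqrt{1-\delta},-\sqrt\delta).
\]
For $x\in\{0,1\}^m$, let $\phi_x=\bigotimes_i\phi_{x_i}$, a unit vector in $H=(\mathbb R^2)^{\otimes m}$. A standard Gaussian vector $\xi\in H$ defines a field $g(x)=\ip{\xi}{\phi_x}$. Its values are standard Gaussians, and neighbors have correlation $1-2\delta$.

Fix a smooth nondecreasing $\sigma$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Define the angles
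\[
a_{x,0}(\xi)=\frac\pi2\,\sigma\big(\theta(g(x)-\theta)\big),\qquad
a_{x,1}(\xi)=\frac\pi2\prod_{y\in B(x)}\sigma\big(\theta(g(y)-\theta)-1\big).
\]

\begin{framed}
\noindent{\bf The distributions \Yes{} and \No.}
\begin{enumerate}
\item For each \emph{cell} $j\in[M]$, independently draw a standard Gaussian $\xi_j\in H$ and a uniform $s_j\in[m]$.
\item For each $j$, each $x$ and each $c\in\{0,1\}$, toss an independent coin. It shows heads with probability $\sin^2a_{x,c}(\xi_j)$ in \Yes, and $\sin^2a_{x,c}((-1)^{x_{s_j}}\xi_j)$ in \No.
\item Cell $j$ is \emph{warm} at $x$ if its coin $(x,0)$ is heads, and \emph{hot} at $x$ if its coin $(x,1)$ is heads.
\item Set $h(x)=1$ if some cell is hot at $x$, $h(x)=-1$ if no cell is warm at $x$, and $h(x)=0$ otherwise.
\end{enumerate}
\end{framed}

If $a_{x,1}(\xi)>0$, then $a_{y,0}(\xi)=\pi/2$ for all $y\in B(x)$. In particular a hot cell is warm, so $h$ is well defined.

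\begin{lemma}\label{lem:inst}
A \Yes{} instance is Lipschitz. For some constant $0<\gamma\le1/4$, a \No{} instance is $\gamma$-rough with probability at least $\gamma$.
\end{lemma}

\begin{proof}
In a \Yes{} instance, a cell that is hot at $x$ is warm throughout $B(x)$. So there are no jumps.

In a \No{} instance, let $g_j$ be the field of $\xi_j$. For a pair $(x,j)$, let $x'$ be $x$ with bit $s_j$ flipped. Call the pair \emph{good} if $(-1)^{x_{s_j}}g_j\ge\theta+2/\theta$ on $B(x)$, and $|g_i(x)|,|g_i(x')|\le\theta$ for all $i\ne j$. Then $h(x)=1$ and $h(x')=-1$. At both ends of this jump, $j$ is the only cell with $|g_j|>\theta$. So distinct good pairs give disjoint jumps.

The condition on the other cells has probability at least $(1-4/M)^M=\Omega(1)$. For cell $j$ we may ignore the sign, by symmetry. The event $g(x)\ge\theta+3/\theta$ has probability $\Omega(1/M)$. For a neighbor $y$, write $g(y)=(1-2\delta)g(x)+2\sqrt{\delta(1-\delta)}\,\zeta_y$, where $\zeta_y$ is a standard Gaussian independent of $g(x)$. With probability at least $1/2$, all $\zeta_y$ exceed $-2\sqrt{\ln m}$. Since $\delta\theta+\sqrt{\delta\ln m}=o(1/\theta)$, we then have $g\ge\theta+2/\theta$ on $B(x)$.

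The number of good pairs thus has mean $\Omega(2^m)$. It never exceeds $2^m$, and the lemma follows.
\end{proof}

\subsection{Quantum algorithms miss the secrets}\label{sec:adv}

\begin{theorem}\label{thm:indist}
If a quantum algorithm makes $q$ queries and accepts \Yes{} and \No{} instances with probabilities $p$ and $p'$, then $(p-p')^2=O(q^2\log^6m/\sqrt m)$.
\end{theorem}

A query to $h$ can be simulated by $O(1)$ queries of the following kind: given a \emph{label} $(x,c)$, negate the amplitude if the coin $(x,c)$ of some cell is heads. There is also an idle label, on which nothing happens. We count these queries instead.

We store the random choices in superposition. Let $\mu$ be the Gaussian measure on $H$, and let $\cK$ consist of one qubit for each coin of a single cell. In the \Yes{} case, a cell has state space $\cX=L^2(\mu)\otimes\cK$, viewed as $\cK$-valued functions of $\xi$. A coin with angle $a$ is stored as $\cos a\ket0+\sin a\ket1$. Queries use the stored data only as a control, so the output distribution of the algorithm is unchanged.

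Next, rotate every coin qubit back by its angle. This is a unitary change of basis on the stored data alone. Now each cell starts in the constant function $\ket{0\cdots0}$. The event that coin $(x,c)$ is heads becomes the projection $(P\psi)(\xi)=P(\xi)\psi(\xi)$, where $P(\xi)$ projects the qubit of that coin onto
\[
\sin a_{x,c}(\xi)\,\ket0+\cos a_{x,c}(\xi)\,\ket1 .
\]
In the \No{} case the state space is $\cX'=\mathbb C^m\otimes\cX$. The new register starts in $u=m^{-1/2}\sum_s\ket s$, and the projection is
\[
P'(\xi)=\sum_s\ket s\langle s|\otimes P\big((-1)^{x_s}\xi\big).
\]
For the idle label, put $P=0$ and $P'=0$. A subscript $j$ means that an operator acts on cell $j$. A query applies $2Q-1$, where $Q=\prod_j(1-P_j)$ is controlled by the label. In the \No{} case it applies $2Q'-1$, defined in the same way.

The proof rests on two lemmas about a single cell. The operator $L$ measures the spread of the excitations, and $V$ translates between the two cases. Neither depends on the label, and both act trivially on $\cK$.

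\begin{lemma}\label{lem:spread}
There is a bounded operator $L\ge0$ on $L^2(\mu)$, vanishing on constants, such that for every label and every $\psi\in\cX$,
\[
\|[L^2,P]\psi\|^2=O\big(\|L\psi\|^2+\|\psi\|^2/M\big).
\]
The same holds for $P'$ and $\psi\in\cX'$.
\end{lemma}
\begin{proof}Deferred to \S\ref{sec:spread}.\end{proof}

\begin{lemma}\label{lem:translate}
There is a contraction $V:L^2(\mu)\to\mathbb C^m\otimes L^2(\mu)$ with $V1=u\otimes1$ such that, for every label and every $\psi\in\cX$, the operator $J=P'V-VP$ satisfies
\[
\|J\psi\|^2=O\Big(\frac{\log^{12}m}{m}\Big)\big(\|L\psi\|^2+\|\psi\|^2/M\big).
\]
The same holds for $J^\dagger$ and $\psi\in\cX'$. Here $L$ is the operator constructed for Lemma~\ref{lem:spread}.
\end{lemma}
\begin{proof}Deferred to \S\ref{sec:translate}.\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:indist}]
Let $\Psi_t$ and $\Psi'_t$ be the joint states of the algorithm and the cells just before query $t+1$, in the two cases. Distinct labels are orthogonal, so both lemmas remain valid for superpositions of labels.

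We first bound the total spread. Let $\cN=\sum_jL_j^2$ and $z_t=\ip{\Psi_t}{\cN\Psi_t}$. Then $z_0=0$, and only queries change this quantity. We have
\[
z_{t+1}-z_t=-4\,\mathrm{Re}\ip{(1-Q)\Psi_t}{\cN Q\Psi_t}\le4\|(1-Q)\cN Q\Psi_t\|.
\]
Observe that $(1-Q)L_j^2Q=P_jL_j^2Q=-[L_j^2,P_j]Q$. The range of this operator is fixed by $P_j$ and killed by every other $P_i$, so these ranges are orthogonal. Lemma~\ref{lem:spread} gives
\[
\|(1-Q)\cN Q\Psi_t\|^2=O\big(\ip{Q\Psi_t}{\cN Q\Psi_t}+1\big)=O(z_t+z_{t+1}+1).
\]
The last step holds because $Q\Psi_t$ is the average of the states before and after the query. Hence $\sqrt{z_{t+1}+1}-\sqrt{z_t+1}\le O(1)$. The same argument applies to $\Psi'_t$. For all $t<q$, we get
\begin{equation}\label{eq:spread}
\ip{Q\Psi_t}{\cN Q\Psi_t}=O(q^2),\qquad\ip{Q'\Psi'_t}{\cN Q'\Psi'_t}=O(q^2).
\end{equation}

Now let $\Gamma=V^{\otimes M}$. As in the adversary method~\cite{Amb02,HLS07}, we follow $\ip{\Psi'_t}{\Gamma\Psi_t}$. It starts at $1$, and the algorithm's own unitaries preserve it. A query changes it by at most
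\[
2\|(1-Q')\Gamma Q\Psi_t\|+2\|(1-Q)\Gamma^\dagger Q'\Psi'_t\|.
\]
Use $1-Q'\le\sum_jP'_j$, the fact that each $V_i$ is a contraction, and $P_jQ=0$. By Lemma~\ref{lem:translate} and \eqref{eq:spread},
\[
\|(1-Q')\Gamma Q\Psi_t\|^2\le\sum_j\|P'_jV_jQ\Psi_t\|^2=\sum_j\|J_jQ\Psi_t\|^2=O(q^2\log^{12}m/m).
\]
The second term is bounded in the same way, using $J^\dagger$. So the final inner product is within $O(q^2\log^6m/\sqrt m)$ of $1$. But $\Gamma$ is a contraction that commutes with the final measurement, so this inner product has modulus at most
\[
\sqrt{pp'}+\sqrt{(1-p)(1-p')}\le1-(p-p')^2/2.\qedhere
\]
\end{proof}

\subsection{Wrapping it up with the lift}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:classical}]
Take $\gamma$ from Lemma~\ref{lem:inst}, and set $c=c_0\gamma$ and $\eps_0=c/(2C_0)$. Given $r\ge2$ and $\eps\le\eps_0$, put
\[
r'=\min\big\{r,\lfloor\sqrt n/(2C_0)\rfloor\big\},\qquad
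m=\big\lfloor\min\{cr'\sqrt n/\eps,\ n/C_0\}\big\rfloor .
\]
Then $m$ and $r'$ satisfy \eqref{eq:params}, and $m=\Omega(\min\{r\sqrt n/\eps,n\})$. With range size $r'$, the lift of a $\gamma$-rough function is $\eps$-far from monotone with probability at least $c$. Given a $q$-query $\eps$-tester, reduce its error by repetition and run it on $O(1)$ independent lifts. This distinguishes Lipschitz functions from $\gamma$-rough ones with $O(q)$ queries and error at most $\gamma/4$.

Suppose the tester is quantum. By Lemma~\ref{lem:inst}, the resulting algorithm has $p-p'\ge\gamma/2$. Theorem~\ref{thm:indist} gives $q=\Omega(m^{1/4}/\log^3m)$. For $r=2$ and $\eps=\eps_0$, this is Theorem~\ref{thm:main}.

Suppose the tester is classical. We recall the argument of~\cite{BBM12,JR13}. Alice holds $S\subseteq[m]$ and Bob holds $S'\subseteq[m]$. Let $h=(\chi_S+\chi_{S'})/2$, where $\chi_S(z)=(-1)^{\sum_{i\in S}z_i}$. If the sets are disjoint, each edge changes at most one of the two parities, so $h$ is Lipschitz. If $i\in S\cap S'$, every point with $\chi_S=\chi_{S'}$ lies on a jump in direction $i$, so $h$ is $1/4$-rough. With shared randomness, the players simulate each query by exchanging two bits. Deciding disjointness with bounded error takes $\Omega(m)$ bits~\cite{KS92,Raz92}, so $q=\Omega(m)$.
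\end{proof}

\subsection{Proof of Lemma~\ref{lem:spread}}\label{sec:spread}

The idle label is trivial, so fix a label $(x,c)$. Let $\Delta_i$ be the projection on $H$ that acts on factor $i$ by projecting onto the line orthogonal to $\phi_{x_i}$. Set $\Delta=\sum_i\Delta_i$. We think of $\Delta$ as the distance from $x$. Let $\Pi$ project onto the eigenspaces of $\Delta$ with eigenvalues $0$ and $1$. Its range has dimension $m+1$ and contains $\phi_y$ for every $y\in B(x)$. Write $\Pi^\perp=1-\Pi$. Let $\Av$ be the operator that averages a function of $\xi$ over the component $\Pi\xi$.

Let $P_0$ project the qubit of coin $(x,c)$ onto $\ket1$. We use only two properties of $P$, and $P'$ shares both.
\begin{itemize}
\item[(P1)] $P(\xi)$ is a projection that depends only on $\Pi\xi$. Its first and second derivatives have norm $m^{O(1)}$.
\item[(P2)] $P(\xi)=P_0$ unless $|g(x)|>\theta$, an event of probability $2/M$. In particular, $\|(P-P_0)\Av\|\le\sqrt{2/M}$.
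\end{itemize}

We also need a distance between two excitations that does not refer to $x$. On $H\otimes H$, let $D_i$ act on the two copies of factor $i$ by projecting onto the orthogonal complement of $\mathrm{span}\{\phi_0\otimes\phi_0,\,\phi_1\otimes\phi_1\}$. Set $D=\sum_iD_i$. It commutes with swapping the two copies of $H$.

Let $\beta$ be the squared norm of the image of $\phi_0\otimes\phi_0^\perp$ under this projection, where $\phi_0^\perp$ is a unit vector orthogonal to $\phi_0$. By reflection, $\phi_1$ gives the same value. The antisymmetric part of the vector survives the projection, so $1/2\le\beta\le1$. Define the weights
\[
W=e^{\sqrt D}\ \text{ on }H\otimes H,\qquad w=e^{\sqrt{\beta\Delta}}\ \text{ on }H .
\]
The next claim says that the two distances agree when one excitation is near $x$.

\begin{claim}\label{clm:two}
$\|W(\Pi\otimes w^{-1})\|=O(\sqrt m)$ and $\|(\Pi\otimes w)W^{-1}\|=O(\sqrt m)$.
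\end{claim}

\begin{proof}
The projection $D_i$ kills $\phi_{x_i}\otimes\phi_{x_i}$, so its compression to $\phi_{x_i}\otimes\mathbb R^2$ is $\beta\Delta_i$. Hence the compression of $t^D$ to $\phi_x\otimes H$ is $(1-\beta+\beta t)^\Delta$, for every $t$. It follows that the compression of $W^{\pm2}$ acts on the eigenspace $\Delta=k$ as the scalar $\Exp[e^{\pm2\sqrt X}]$, where $X\sim\Bin(k,\beta)$. For $k\ge1$ we have $|\sqrt X-\sqrt{\beta k}|\le|X-\beta k|/\sqrt{\beta k}$. By Hoeffding's inequality, the scalar is $O(e^{\pm2\sqrt{\beta k}})$. Thus, for all $v\in H$,
\[
\|W^{\pm1}(\phi_x\otimes v)\|=O(\|w^{\pm1}v\|).
\]
The range of $\Pi$ has an orthonormal basis consisting of $\phi_x$ and the $m$ vectors obtained by replacing one factor $\phi_{x_i}$ with $\phi_{x_i}^\perp$. For such a vector, apply the same argument to the other $m-1$ coordinates. Omitting coordinate $i$ changes $W$ and $w$ by commuting factors between $1$ and $e$, so the same bound holds. Cauchy--Schwarz over the basis gives $\|W^{\pm1}(\Pi\otimes w^{\mp1})\|=O(\sqrt m)$. Taking an adjoint gives the second bound.
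\end{proof}

For a vector-valued function $\psi$ of $\xi$, regard $\nabla\psi$ and $\nabla^2\psi$ as having additional indices in $H$ and $H\otimes H$. With all norms taken in $L^2(\mu)$, define
\[
\|\psi\|_*^2=\|\psi\|^2+\|\nabla\psi\|^2+\|W\nabla^2\psi\|^2 .
\]
This norm does not depend on $x$.

\begin{claim}\label{clm:reg}
There is an absolute constant $C$ with the following properties.
{\em (a)} Let $\psi$ be a polynomial and $\psi_1=(1-\Av)\psi$. Then both $\chi=\psi_1$ and $\chi=P\psi_1$ satisfy $\|\chi\|_*+\|w\nabla\chi\|\le m^C\|\psi\|_*$.
{\em (b)} If $\psi$ is constant, then $\|(P-P_0)\psi\|_*\le m^C\|\psi\|$.
\end{claim}

\begin{proof}
We have $\nabla\Av\psi=\Av\Pi^\perp\nabla\psi$ and $\nabla^2\Av\psi=\Av(\Pi^\perp\otimes\Pi^\perp)\nabla^2\psi$. By Claim~\ref{clm:two}, $\|W(\Pi\otimes1)W^{-1}\|=O(m)$, and by symmetry the same holds for $1\otimes\Pi$. So $\|\Av\psi\|_*=O(m^2)\|\psi\|_*$, which bounds $\|\psi_1\|_*$.

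Next, $\nabla\psi_1=\Pi\nabla\psi+(1-\Av)\Pi^\perp\nabla\psi$, and $\|w\Pi\|\le e$. The Gaussian Poincar\'e inequality in the variables $\Pi\xi$ says that $\|(1-\Av)F\|\le\|\Pi\nabla F\|$. Applying it to $F=w\Pi^\perp\nabla\psi$ gives
\[
\|w\nabla\psi_1\|\le e\|\nabla\psi\|+\|(\Pi\otimes w)\nabla^2\psi\|=O(\sqrt m)\|\psi\|_* .
\]
For $P\psi_1$, use the product rule. By (P1), every derivative index of $P$ lies in the range of $\Pi$. Hence $\|\nabla(P\psi_1)\|\le\|w\nabla(P\psi_1)\|\le\|w\nabla\psi_1\|+m^{O(1)}\|\psi_1\|$. By the first bound of Claim~\ref{clm:two},
\begin{align*}
\|W\nabla^2(P\psi_1)\|&\le\|W\nabla^2\psi_1\|+2\|W(\nabla P\otimes\nabla\psi_1)\|+\|W(\nabla^2P)\psi_1\|\\
&\le\|W\nabla^2\psi_1\|+m^{O(1)}\big(\|w\nabla\psi_1\|+\|\psi_1\|\big).
\end{align*}
This proves (a). Part (b) is the same computation with all derivatives falling on $P$.
\end{proof}

We now define $L$. Distinct Hermite degrees are orthogonal for $\|\cdot\|_*$, and each degree is finite-dimensional. So $\|\psi\|_*^2=\ip\psi{\Phi\psi}$ for an operator $\Phi$ with an eigenbasis of polynomials. It equals $1$ on constants and is at least $2$ on their orthogonal complement. Put $K=2C+14$ and
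\[
L=\min\Big\{m,\ \Big\lceil\frac{\log\Phi}{K\log m}\Big\rceil\Big\}.
\]
Call the eigenvalues $0,\dots,m$ of $L$ \emph{levels}, and let $\Lambda_k$ project onto level $k$. Level $0$ consists of the constants. Directly from the definition,
\begin{equation}\label{eq:levels}
\|\psi\|_*\le m^{Kk/2}\|\psi\|\ \text{ if $\psi$ has levels at most $k<m$},\qquad
\Big\|\sum_{l\ge k'}\Lambda_l\chi\Big\|\le m^{-K(k'-1)/2}\|\chi\|_*\ \text{ for all }\chi .
\end{equation}

Let $k'\ge k+2$. Since $P_0$ commutes with $L$, we have $\Lambda_{k'}P\Lambda_k=\Lambda_{k'}(P-P_0)\Lambda_k$. Insert $1=\Av+(1-\Av)$ before $\Lambda_k$. By (P2), Claim~\ref{clm:reg}(a) and \eqref{eq:levels},
\[
\|\Lambda_{k'}P\Lambda_k\|\le\sqrt{2/M}+2m^{C-K/2}=O(m^{-5}).
\]
As $P$ is self-adjoint, this holds whenever $|k-k'|\ge2$.

Suppose $\psi$ is orthogonal to the constants, so that $\|\psi\|\le\|L\psi\|$. Expand
\[
[L^2,P]\psi=\sum_{k,k'}(k'^2-k^2)\Lambda_{k'}P\Lambda_k\psi .
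\]
The terms with $k'=k+1$ are mutually orthogonal, and their sum has norm at most $3\|L\psi\|$. The same is true for $k'=k-1$. The other terms contribute $O(m^4\cdot m^{-5})\|\psi\|$.

Suppose instead that $\psi$ is constant. Then $[L^2,P]\psi=L^2\chi$ with $\chi=(P-P_0)\psi$. By (P2), Claim~\ref{clm:reg}(b) and \eqref{eq:levels},
\[
\|L^2\chi\|\le\|\chi\|+m^{2+C-K/2}\|\psi\|=O(M^{-1/2})\|\psi\| .
\]
Adding the two cases proves the lemma. \qed

\subsection{Proof of Lemma~\ref{lem:translate}}\label{sec:translate}

We keep the notation of \S\ref{sec:spread} and set $\eta=\delta^{-3/2}m^{-1/2}$. Define the isometry
\[
Z_x:H\to\mathbb C^m\otimes H,\qquad Z_xv=m^{-1/2}\sum_s(-1)^{x_s}\ket s\otimes v .
\]
The first step is to imitate $Z_x$ on vectors near $x$ without knowing $x$.

\begin{claim}\label{clm:Z}
There is a contraction $Z:H\to\mathbb C^m\otimes H$ such that, for every $x$, both $\|(Z-Z_x)v\|$ and $\|(Z-Z_x)^\dagger v\|$ are $O(\eta)\|(\Delta+1)^{1/2}v\|$ for all $v$ in the respective domain.
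\end{claim}

\begin{proof}
Suppose that $F_s$ acts on factor $s$, with $F_s=F_s\Delta_s$ and $\|F_s\|\le a$. Then
\begin{equation}\label{eq:ladder}
\sum_s\|F_sv\|^2\le a^2\ip v{\Delta v},\qquad
\Big\|\sum_sF_s^\dagger v_s\Big\|^2\le a^2\sum_s\ip{v_s}{(\Delta+1)v_s}.
\end{equation}
The first bound is immediate. For the second, note that $y_s=F_s^\dagger v_s$ lies in the range of $\Delta_s$. A joint eigenvector of the $\Delta_i$ with $\Delta=k$ appears in at most $k$ of the $y_s$. So Cauchy--Schwarz gives $\|\sum_sy_s\|^2\le\sum_s\ip{y_s}{\Delta y_s}$. Finally, $\Delta\le(\Delta-\Delta_s)+1$, and $\Delta-\Delta_s$ commutes with $F_s$.

Let $U$ be the operator on $\mathbb R^2$ with $U\phi_0=\phi_0$ and $U\phi_1=-\phi_1$. It is antidiagonal with entries $\sqrt{(1-\delta)/\delta}$ and $\sqrt{\delta/(1-\delta)}$, so $\|U\|\le\delta^{-1/2}$. Let $U_s$ be $U$ acting on factor $s$, and define $\widetilde Z=m^{-1/2}\sum_s\ket s\otimes U_s$. Applying \eqref{eq:ladder} to $F_s=U_s-(-1)^{x_s}$ shows that $\widetilde Z$ satisfies both required bounds.

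It remains to make $\widetilde Z$ a contraction. Let
\[
Y=\widetilde Z^\dagger\widetilde Z-1=\frac1m\sum_sY_s,\qquad Y_s=U_s^\dagger U_s-1 .
\]
Since $U$ preserves the norm of $\phi_{x_s}$, we have $(1-\Delta_s)Y_s(1-\Delta_s)=0$. So $Y_s=F_s+F_s^\dagger$ for $F_s=(1-\Delta_s/2)Y_s\Delta_s$, which has norm at most $1/\delta$. By \eqref{eq:ladder} and Cauchy--Schwarz,
\[
\|Yv\|\le2\delta^{-1}m^{-1/2}\|(\Delta+1)^{1/2}v\| .
\]
Set $Z=2\widetilde Z(2+Y)^{-1}$. Then $Z^\dagger Z=4(1+Y)(2+Y)^{-2}\le1$, and $Z-\widetilde Z=-\widetilde Z(2+Y)^{-1}Y$, where $2+Y\ge1$. Hence
\[
\|(Z-\widetilde Z)v\|\le\delta^{-1/2}\|Yv\|,\qquad\|(Z-\widetilde Z)^\dagger v\|\le\|Y\widetilde Z^\dagger v\| .
\]
Finally, $\Delta+1$ is within a factor $2$ of $\Delta-\Delta_s+1$, which commutes with $U_s$. This gives $\|(\Delta+1)^{1/2}\widetilde Z^\dagger v\|\le\sqrt{2/\delta}\,\|(\Delta+1)^{1/2}v\|$ and completes the proof.
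\end{proof}

We use the standard isometry between the degree-$k$ Hermite component of $\psi\in L^2(\mu)$ and a symmetric tensor $\psi_{(k)}\in H^{\otimes k}$; see~\cite{Jan97}. Replacing $\xi$ by $-\xi$ multiplies $\psi_{(k)}$ by $(-1)^k$. If $w^{(1)}$ denotes $w$ acting on the first copy of $H$, then $\|w\nabla\psi\|^2=\sum_kk\|w^{(1)}\psi_{(k)}\|^2$. The degree of $\psi$ in the variables $\Pi\xi$ counts the tensor factors that lie in the range of $\Pi$.

Define $V$ one degree at a time. For even $k$, it sends $\psi_{(k)}$ to $u\otimes\psi_{(k)}$. For odd $k$, it applies $Z$ to the first copy of $H$ and then projects onto symmetric tensors. Thus $V$ is a contraction, and $V1=u\otimes1$. Define $V_x$ in the same way from $Z_x$. Then
\[
(V_x\psi)(\xi)=m^{-1/2}\sum_s\ket s\otimes\psi\big((-1)^{x_s}\xi\big),
\]
so $P'V_x=V_xP$. We therefore have two expressions for $J$:
\begin{equation}\label{eq:J}
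J=P'(V-V_x)-(V-V_x)P=(P'-P_0)V-V(P-P_0).
\end{equation}
By Claim~\ref{clm:Z},
\begin{equation}\label{eq:VVx}
\|(V-V_x)\chi\|^2=O(\eta^2)\sum_{k\ge1}\ip{\chi_{(k)}}{(\Delta+1)^{(1)}\chi_{(k)}} .
\end{equation}
For every $t\ge0$ we have $\Delta\le t+me^{-\sqrt t}w^2$, because $\Delta\le m$ and $\beta\ge1/2$. Hence
\begin{equation}\label{eq:VVx2}
\|(V-V_x)\chi\|^2=O(\eta^2)\big((t+1)\|\chi\|^2+me^{-\sqrt t}\|w\nabla\chi\|^2\big).
\end{equation}

\emph{Constants.} Let $\psi$ be constant. Then $V-V_x$ kills both $\psi$ and $P_0\psi$, so $J\psi=-(V-V_x)\chi$ with $\chi=(P-P_0)\psi$. This function depends only on $\Pi\xi$, so $\Delta\le1$ on all its tensor factors. By \eqref{eq:VVx} and (P2), $\|J\psi\|=O(\eta M^{-1/2})\|\psi\|$.

\emph{Levels $1$ to $k$, for $k<m$.} Let $\psi$ lie in these levels, and split it as $\Av\psi+\psi_1$. For $\psi_1$, use the first expression in \eqref{eq:J}. By Claim~\ref{clm:reg}(a) and \eqref{eq:levels}, both $\chi=\psi_1$ and $\chi=P\psi_1$ satisfy $\|w\nabla\chi\|\le m^{C+Kk/2}\|\psi\|$. Taking $\sqrt t=(2C+Kk+1)\ln m$ in \eqref{eq:VVx2} gives $\|J\psi_1\|=O(\eta k\log m)\|\psi\|$.

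For $\Av\psi$, use the second expression in \eqref{eq:J}. The term $V(P-P_0)\Av\psi$ has norm at most $\sqrt{2/M}\,\|\psi\|$. The function $\Av\psi$ has no tensor factor in the range of $\Pi$, and $V$ alters at most one factor. So $F=V\Av\psi$ is affine in $\Pi\xi$. For each fixed $\Pi^\perp\xi$, Gaussian hypercontractivity gives $\Exp\|F\|^4\le9(\Exp\|F\|^2)^2$. By (P2) and Cauchy--Schwarz, $\|(P'-P_0)F\|=O(M^{-1/4})\|\psi\|$. Since $M^{-1/4}\le\eta$, we conclude that
\[
\|J\psi\|=O(\eta k\log m)\|\psi\| .
\]

\emph{Level $m$.} Here the same bound holds trivially, since $\|J\|\le2$.

Split a general $\psi$ into level $0$, level $m$, and $O(\log m)$ dyadic ranges of levels in between. Cauchy--Schwarz gives
\[
\|J\psi\|^2=O(\eta^2\log^3m)\big(\|L\psi\|^2+\|\psi\|^2/M\big),
\]
and $\eta^2\log^3m=O(\log^{12}m/m)$.

For $J^\dagger$, take adjoints in \eqref{eq:J}. The bounds \eqref{eq:VVx} and \eqref{eq:VVx2} hold for $(V-V_x)^\dagger$, by the second half of Claim~\ref{clm:Z}. The operator $(V-V_x)^\dagger$ kills constants, $V^\dagger$ alters at most one tensor factor, and $P'$ satisfies (P1) and (P2). So the same three cases apply with $P$ and $P'$ exchanged. \qed

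\subsection{Proof of Theorem~\ref{thm:real}}

Chakrabarty and Seshadhri~\cite{CS13b} give a distribution on comparable pairs of $[k]^d$ under which any $\eps$-far function, with any range, shows a violation with probability $\Omega(\eps/n)$. Amplitude amplification~\cite{BHMT02} then gives the upper bound.

For the lower bound, we combine Fischer's Ramsey argument~\cite{Fis04} and the lexicographic functions of~\cite{CS14} with the polynomial method. Let $A(f)$ be the acceptance probability of a $q$-query quantum tester. It is a sum of functions, each depending on at most $2q$ values of $f$~\cite{BBCMW01}. Let $f_Y$ equal $f$ on $Y$ and $0$ elsewhere. M\"obius inversion gives
\[
A(f)=\sum_{|X|\le2q}c_X(f),\qquad c_X(f)=\sum_{Y\subseteq X}(-1)^{|X\setminus Y|}A(f_Y).
\]
Here $X$ ranges over subsets of the domain, $c_X$ depends only on $f|_X$, and $|c_X|\le2^{2^n}$. Round $c_X$ to the nearest multiple of $2^{-2^n}/100$, and call the result $\tilde c_X$.

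For each $t\le2^n$, color every $t$-subset of $[R]$ by the following table. For each $X$ of size $t$ and each linear order on $X$, record the value of $\tilde c_X$ when the subset is assigned to $X$ in that order. The number of colors depends only on $n$. By Ramsey's theorem, for large $R$ there is a set $I\subseteq[R]$ of size $2^n$ in which subsets of equal size have equal colors. For a bijection $f$ from the domain onto $I$, the value $\tilde c_X(f)$ then depends only on the order in which $f$ puts $X$.

Identify $[k]^d$ with $\{0,1\}^n$ by concatenating binary expansions. The lexicographic order extends the order of the grid. Let $\ell=\lfloor\log_2(1/2\eps)\rfloor\le n/2$, and write points as $(b,y)$ with $b\in\{0,1\}^\ell$. Consider a string $z=(z_b)_b$ with $z_b\in\{0,1\}^{n-\ell}$. Let $f_z(b,y)$ be the element of $I$ whose rank equals the lexicographic rank of $(b,y\oplus z_b)$.

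The function $f_0$ is monotone. Suppose bit $i$ of $z_b$ is $1$. Then the $2^{n-\ell-1}$ pairs with prefix $b$ that differ only in bit $i$ of $y$ are disjoint violations. So $f_z$ is $\eps$-far from monotone for every $z\ne0$.

The order in which $f_z$ puts $X$ depends on at most $|X|-1$ bits of $z$, at most one for each branching node in the binary trie of $X$. Hence $\sum_X\tilde c_X(f_z)$ is a polynomial in $z$ of degree at most $2q$, and it is within $1/100$ of $A(f_z)$. One minus this polynomial approximates the OR of $2^\ell(n-\ell)=\Omega(n/\eps)$ bits to within $0.35$. Such a polynomial has degree $\Omega(\sqrt{n/\eps})$, by the theorem of Nisan and Szegedy~\cite{NS94}. \qed

\section{Conclusion}

Quantum queries give at most a polynomial speedup for testing monotonicity of Boolean functions. Classically, for constant distance, the complexity is $\min\{r\sqrt n,n\}$ up to logarithmic factors for every range size $r$. The Boolean quantum exponent remains open. By Lemma~\ref{lem:lift}, an $\Omega(\sqrt m)$ quantum bound for distinguishing Lipschitz functions from rough ones would show that the tester of~\cite{BB15} is optimal up to a logarithm. Our argument stops at $m^{1/4}$ because the error of $V$ grows with the spread of a cell. Are there instances in which a quantum algorithm cannot follow a cell at all, or can following cells be turned into a faster tester?

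\end{document}
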